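\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\x}{{\bf x}}
\newcommand{\y}{{\bf y}}
\newcommand{\p}{{\bf p}}
\newcommand{\X}{\widetilde{\bf X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dtv}{d_{\rm TV}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Trace reconstruction with arbitrary deletion probabilities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A trace of a string $\x\in\{0,\dots,m-1\}^n$ is obtained by deleting its letters independently at random. Hartung, Holden, and Peres showed that $\exp(O(n^{1/3}))$ traces determine $\x$ with high probability when the deletion probability depends on the letter, or depends on the position in a known and regular way. We prove that $\exp(e^{O(\sqrt{\log n})})=\exp(n^{o(1)})$ traces suffice for arbitrary unknown deletion probabilities bounded away from $1$. For known periodic probabilities we need $\exp((\log n)^{3+o(1)})$ traces, and for unknown probabilities depending on the letter we need $\exp((\log n)^{2+o(1)})$. The last bound is new even for a constant deletion probability, where the best previous bound was $\exp((\log n)^{3+o(1)})$.
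\end{abstract}

\maketitle

\section{Introduction}

Let $n,m\ge2$, and write $[m]=\{0,\dots,m-1\}$. Given a string $\x=(x_0,\dots,x_{n-1})\in[m]^n$ and retention probabilities $\p=(p_0,\dots,p_{n-1})$, the deletion channel keeps $x_t$ with probability $p_t$ and deletes it with probability $q_t=1-p_t$, independently for different $t$. The surviving letters, in their original order, form the \emph{trace} $\X$, whose law we denote by $\mu_{\x,\p}$. We ask how many independent traces are needed to recover an arbitrary $\x$ with probability at least $1-\eps$. Following Hartung, Holden, and Peres \cite{HHP}, we distinguish two cases.
\begin{itemize}
\item[(I)] The probability $p_t$ is attached to the position $t$.
\item[(II)] Each letter $a\in[m]$ has a probability $p^{(a)}$, and $p_t=p^{(x_t)}$.
\end{itemize}

For a known constant deletion probability, Holenstein, Mitzenmacher, Panigrahy, and Wieder \cite{HMPW} obtained the bound $\exp(\widetilde O(n^{1/2}))$. It was lowered to $\exp(O(n^{1/3}))$ by De, O'Donnell, and Servedio \cite{DOS} and by Nazarov and Peres \cite{NP}, and then to $\exp(\widetilde O(n^{1/5}))$ by Chase \cite{Chase}. In 2026 Burudgunte, Valiant, and Wang \cite{BVW} proved a quasipolynomial bound. The best bound of which we are aware is $\exp(O((\log n)^3(\log\log n)^6))$, from two preprints of OpenAI \cite{OA1,OA2}. A third preprint \cite{OA3} shows that $n^{\Omega(\log\log n)}$ traces are necessary.

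Much less is known when the probabilities vary. In Case (I), it is proved in \cite{HHP} that $\exp(O(n^{1/3}))$ traces suffice if the $p_t$ are known, bounded away from zero, and either $2$-periodic or weakly monotone, meaning that $p_t>p_u/2+\delta$ for $t<u$. The same bound is proved there for Case (II) with unknown probabilities. We know of no later improvement in Case (I). The upper bounds in \cite{Chase,BVW,OA1,OA2} assume that the channel acts in the same way at every position, as does the extension of the bound $\exp(O(n^{1/3}))$ to other channels in \cite{CDRV}.

\subsection{Main results}
Throughout, $n$, $m$, and a lower bound $\delta$ for the retention probabilities are known. Our first theorem concerns Case (I).

\begin{theorem}\label{thm:position}
Let $\delta,\eps\in(0,1)$, and suppose that $p_t\ge\delta$ for all $t$. Every $\x\in[m]^n$ can be recovered from $T$ independent traces with probability at least $1-\eps$, where $T$ is as follows.
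\begin{itemize}
\item[(i)] If the $p_t$ are arbitrary and unknown, then $T=\lceil\exp(e^{C\sqrt{\log n}})\rceil$ with $C=C(\delta,\eps,m)$.
\item[(ii)] If the $p_t$ are known and have period $P$, then for any $\alpha>3$ we may take $T=\lceil\exp(C(\log n)^\alpha)\rceil$ with $C=C(\alpha,\delta,\eps,m,P)$.
\end{itemize}
\end{theorem}

Part (i) replaces the exponent $n^{1/3}$ of \cite[Theorem 1.1]{HHP} by $n^{o(1)}$, and requires neither regularity nor knowledge of $\p$. Since one estimator works for all pairs $(\x,\p)$, the probabilities may also depend on $\x$ in any way, for instance on the letters surrounding each position. In Case (II) we obtain a smaller bound.

\begin{theorem}\label{thm:letter}
Let $\delta,\eps\in(0,1)$ and $\alpha>2$. Suppose that the probabilities $p^{(a)}$ are unknown and at least $\delta$. There is a constant $C=C(\alpha,\delta,\eps,m)$ such that every $\x\in[m]^n$ can be recovered from $T=\lceil\exp(C(\log n)^\alpha)\rceil$ independent traces with probability at least $1-\eps$.
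\end{theorem}

In particular, for the classical deletion channel the power of $\log n$ drops from $3+o(1)$ to $2+o(1)$. Both theorems concern the number of traces only. We make no claim about running time or optimality.

\medskip
{\bf Outline of the paper:} In Section \ref{sec:prep} we show that any two strings are told apart by a weighted count of short subsequences. The weights can be chosen in either of two regions of the unit disk. In Section \ref{sec:position} we prove Theorem \ref{thm:position} by giving a trace with $D$ deletions the weight $z^D$ and continuing analytically from $z=1$ to $z=0$, where the channel deletes nothing. Theorem \ref{thm:letter} is proved in Section \ref{sec:letter}.

\medskip
{\bf Relation to earlier methods:} The idea of zooming out from the first disagreement by repeatedly multiplying statistics is due to \cite{BVW}. Several further ingredients of Section \ref{sec:prep} appear in \cite{OA1,OA2}: an induction on the input string, products of at most four windowed Fourier sums with small total frequency, and a chain of pairs of frequencies found by Poisson's inequality. In particular, Step 3 of Lemma \ref{lem:step} is the chain argument of \cite{OA2}, and Lemma \ref{lem:move} is a variant of a continuation argument in \cite{OA1}. In those papers each step multiplies the logarithm of the signal by about $8$. We bring this factor arbitrarily close to $4$ by carrying statistics at many scales at once, and using one of them to build the chain for another. This step and the weighting argument of Section \ref{sec:position} are the main new points. The use of a second deletion channel in Section \ref{sec:letter} comes from \cite{HHP}.

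\section{Preparatory lemmas}\label{sec:prep}

Until Section \ref{sec:tv}, fix distinct binary strings $\x,\y\in\{0,1\}^n$, and let $d$ be the first position where they differ. We write $\D$ for the open unit disk. The constants $c,C>0$ may change from line to line and never depend on $n$ or on the strings.

\subsection{Weighted subsequence counts}

A \emph{pattern} consists of an integer $r\ge1$ and a set $E\subset\{1,\dots,r\}$ containing $r$. Given a pattern and a binary string $\x$ of any length $|\x|$, define the polynomial
\[
S_\x(\zeta)=\sum_{0\le t_1<\dots<t_r<|\x|}\ \prod_{j\in E}x_{t_j}\prod_{j=1}^r\zeta_j^{\,t_j-t_{j-1}-1},\qquad t_0:=-1 .
\]
For $\zeta\in\D^r$ we have $|S_\x(\zeta)|\le W(\zeta):=\prod_j(1-|\zeta_j|)^{-1}$. For constant probabilities, identities like the next one are used in \cite{Chase,CDLSS}.

\begin{lemma}\label{lem:identity}
For all $w\in\mathbb C^r$,
\begin{equation}\label{eq:identity}
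\E S_{\X}(w)=\sum_{0\le t_1<\dots<t_r<n}\ \prod_{j\in E}x_{t_j}\prod_{j=1}^r\Big(p_{t_j}\prod_{t_{j-1}<t<t_j}(1-p_t+p_tw_j)\Big).
\end{equation}
\end{lemma}

\begin{proof}
The terms of $S_{\X}(w)$ correspond to tuples $t_1<\dots<t_r$ of retained positions. The exponent of $w_j$ is the number of retained positions strictly between $t_{j-1}$ and $t_j$. Now use independence.
\end{proof}

We call a pattern together with a point $\zeta\in\D^r$ an \emph{$R$-separator} if
\[
r\le R\qquad\text{and}\qquad |S_\x(\zeta)-S_\y(\zeta)|\ge e^{-R}W(\zeta).
\]
The next three subsections prove the following statement, which does not involve the channel.

\begin{proposition}\label{prop:sep}
Fix $\kappa\in(0,1)$, $b\ge1$, and $\alpha>2$. If $n$ is large enough in terms of these constants, then any distinct $\x,\y\in\{0,1\}^n$ have
\begin{itemize}
\item[(a)] an $e^{C\sqrt{\log n}}$-separator with $\big|\zeta_j-|\zeta_j|\big|\le\kappa(1-|\zeta_j|)$ for all $j$, where $C=C(\kappa)$;
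\item[(b)] a $(\log n)^\alpha$-separator with $\Re\frac1{1-\zeta_j}\ge b$ for all $j$.
\end{itemize}
\end{proposition}

\subsection{Filters and witnesses}

Extend $\x$ and $\y$ by zeros to functions on $\Z$. For $\Re s>0$, the \emph{filter} with parameter $s$ is the operator
\[
K_sf(t)=(1-e^{-\Re s})\sum_{a\ge0}e^{-sa}f(t-a).
\]
A \emph{formula} is a map $\x\mapsto\Phi\x$ built by the following rules. The identity is a formula, and if $\Phi$ and $\Psi$ are formulas, then so are $K_s\Phi$ and the pointwise product $\Phi\cdot\Psi$. The \emph{size} of a formula is its number of filters, counted with repetition. The complex conjugate of a formula is the formula with conjugated parameters. We always have $|\Phi\x(t)|\le1$, and $\Phi\x(t)=0$ for $t<0$. Since filters only look backwards, $\Phi\x(t)=\Phi\y(t)$ for $t<d$.

Let $\nabla f(t)=f(t)-f(t-1)$. For $\sigma\in(0,1]$ and an integer $L\ge1$, we call $\Phi$ a \emph{$(\sigma,L)$-witness} if $h=\frac12(\Phi\x-\Phi\y)$ satisfies
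\begin{align}
&|h(t)|\ge e^{-L}\quad\text{for some }t\le d+6L/\sigma,\label{eq:W1}\\
&\|\nabla^jh\|_\infty\le(9\sigma)^j\quad\text{for }0\le j\le2L.\label{eq:W2}
\end{align}
Thus a witness detects the difference between the strings while varying slowly. Our aim is to reach $\sigma\le1/n$ with $L$ as small as possible.

Let $\nu=\nu_{\sigma,L}$ be the $2L$-fold convolution of the geometric distribution $(1-e^{-\sigma})e^{-\sigma a}$, $a\ge0$. For real $\theta$,
\begin{equation}\label{eq:window}
K_{\sigma+i\theta}^{2L}f(t)=e^{-i\theta t}\sum_u\nu(t-u)f(u)e^{i\theta u}.
\end{equation}
Applying $\nabla$ to the geometric distribution gives a sequence of $\ell^1$ norm at most $2\sigma$, so
\begin{equation}\label{eq:nusmooth}
\|\nabla^j\nu\|_1\le(2\sigma)^j\qquad(0\le j\le2L).
\end{equation}
The mean of $\nu$ is at most $2L/\sigma$, so $\nu$ gives mass at least $1/2$ to $[0,4L/\sigma]$. Also $e^{\sigma a}\nu(a)$ is a constant multiple of $\binom{a+2L-1}{a}$, which is nondecreasing in $a$. Hence there is an integer $a_*\in[0,4L/\sigma]$ with
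\begin{equation}\label{eq:nulower}
\nu(a_*+a)\ge\frac{\sigma}{10L}e^{-\sigma a}\qquad(a\ge0).
\end{equation}
We will use the discrete Leibniz rule in the form
\begin{equation}\label{eq:leibniz}
\|\nabla^j(fg)\|\le\sum_{l=0}^j\binom jl\|\nabla^lf\|_\infty\|\nabla^{j-l}g\|,
\end{equation}
where $\|\cdot\|$ is the $\ell^1$ or the $\ell^\infty$ norm.

A product of between one and four formulas $K^{2L}_{\sigma+i\theta_l}\Psi_l$ is \emph{$(\sigma,L)$-balanced} if $|\sum_l\theta_l|\le\sigma$. Every such product satisfies \eqref{eq:W2}. Indeed, by \eqref{eq:window} and \eqref{eq:nusmooth}, its value on either string is $e^{-it\sum_l\theta_l}$ times at most four functions whose $j$th differences are bounded by $(2\sigma)^j$. The $j$th differences of the exponential are bounded by $\sigma^j$, and \eqref{eq:leibniz} applies.

\begin{lemma}\label{lem:base}
Let $\sigma\le10^{-3}$ and $L\ge\sigma^{-2}$. Then $K^{2L}_{\sigma+i\theta}$ is a $(\sigma,L)$-witness for some $|\theta|\le\sigma$.
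\end{lemma}

\begin{proof}
The polynomial $H(z)=\frac12\sum_{a\ge0}\nu(a_*-a)(x_{d+a}-y_{d+a})z^a$ is bounded by $1$ on $\overline\D$, and $|H(0)|\ge\sigma/(20L)$. By Jensen's inequality the mean of $-\log|H|$ on the unit circle is at most $\log(20L/\sigma)$. So some $|\theta|\le\sigma$ satisfies
\[
-\log|H(e^{i\theta})|\le\frac\pi\sigma\log\frac{20L}\sigma\le\pi\sqrt L\log(20L^{3/2})\le L.
\]
By \eqref{eq:window}, the balanced formula $K^{2L}_{\sigma+i\theta}$ satisfies \eqref{eq:W1} at $t=d+a_*$.
\end{proof}

\subsection{Passing to a larger scale}

\begin{lemma}\label{lem:step}
Let $k\ge10^3$ and $L\ge k^2$ be integers, and put $L'=\lceil(4+80/k)L\rceil$. Let $\sigma_0\le1/k$ and $\sigma_\ell=\sigma_0k^{-3\ell}$. Suppose that $\Phi_\ell$ is a $(\sigma_\ell,L)$-witness for $\ell=0,\dots,k$, and that
\[
e^{-L/k}\le\sigma\le\sigma_k/k .
\]
Then there is a $(\sigma,L')$-witness which is a product of at most four formulas of the form $K^{2L'}_{\sigma+i\theta}\Phi_\ell$ or $K^{2L'}_{\sigma+i\theta}\overline{\Phi_\ell}$, with $|\theta|\le200\sigma_0$.
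\end{lemma}

\begin{proof}
Note that $4L\le L'\le5L$. Let $\nu=\nu_{\sigma,L'}$, let $a_*$ be the corresponding integer in \eqref{eq:nulower}, and put
\[
t_*=d+\lfloor6L/\sigma_k\rfloor+a_*\le d+6L'/\sigma .
\]
Define
\[
F_\ell(\theta)=K^{2L'}_{\sigma+i\theta}\Phi_\ell\x(t_*),\qquad G_\ell(\theta)=K^{2L'}_{\sigma+i\theta}\Phi_\ell\y(t_*).
\]
Suppose the lemma is false. Balanced products satisfy \eqref{eq:W2}, so every $(\sigma,L')$-balanced product $\Pi$ of the allowed factors obeys
\begin{equation}\label{eq:small}
|\Pi\x(t_*)-\Pi\y(t_*)|\le\eta:=2e^{-L'}.
\end{equation}
In the balance condition, $F_\ell(\theta)$ counts with frequency $\theta$ and $\overline{F_\ell(\theta)}$ with frequency $-\theta$.

\emph{Step 1: a logarithmic integral at each scale.}
Let $h_\ell=\frac12(\Phi_\ell\x-\Phi_\ell\y)$, and define the polynomial
\[
H_\ell(z)=\sum_{t\ge d}\nu(t_*-t)h_\ell(t)z^{t-d}.
\]
By \eqref{eq:window}, $|F_\ell(\theta)-G_\ell(\theta)|=2|H_\ell(e^{i\theta})|$. Let $t_\ell$ be a time at which $h_\ell$ satisfies \eqref{eq:W1}. By \eqref{eq:nulower} and $\log(50L)\le\sqrt L\le L/k$,
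\[
\nu(t_*-t_\ell)\ge\frac{\sigma}{50L}e^{-6L/k}\ge e^{-8L/k}.
\]
Cauchy's estimate for the coefficient of $z^{t_\ell-d}$ now gives a point $z_\ell$ with
\[
|z_\ell|=e^{-\sigma_\ell/k},\qquad|H_\ell(z_\ell)|\ge e^{-B},\qquad B:=(1+14/k)L.
\]
On the other hand, \eqref{eq:W2}, \eqref{eq:nusmooth}, and \eqref{eq:leibniz} show that $|1-z|^{2L}|H_\ell(z)|\le(9\sigma_\ell+2\sigma)^{2L}$ on $\overline\D$. Since $B\le2L$, it follows that $|1-z_\ell|\le30\sigma_\ell$.

Let $\omega_\ell$ be harmonic measure from $z_\ell$, that is,
\[
\omega_\ell(d\theta)=\frac{1-|z_\ell|^2}{2\pi|e^{i\theta}-z_\ell|^2}\,d\theta ,
\]
and let $I_\ell=[-100\sigma_\ell,100\sigma_\ell]$. For $\theta\in[-\pi,\pi]\setminus I_\ell$ we have $|e^{i\theta}-z_\ell|\ge|\theta|/3$. As $1-|z_\ell|^2\le2\sigma_\ell/k$, this yields
\begin{equation}\label{eq:mass}
\omega_\ell(I_\ell)\ge1-1/k .
\end{equation}
Put
\[
\psi_\ell(\theta)=-\log\max\{|F_\ell(\theta)|,|G_\ell(\theta)|\},\qquad\chi_\ell(\theta)=-\log|H_\ell(e^{i\theta})| .
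\]
Then $0\le\psi_\ell\le\chi_\ell$, and $\int\chi_\ell\,d\omega_\ell\le B$ because $\log|H_\ell|$ is subharmonic. The $k+1$ numbers $A_\ell=\int\psi_\ell\,d\omega_\ell$ therefore lie in $[0,B]$, and we may fix $\ell<k$ such that
\begin{equation}\label{eq:pigeon}
A_{\ell+1}\ge A_\ell-B/k .
\end{equation}

\emph{Step 2: choice of frequencies.}
Let $\xi\in I_{\ell+1}$. Since $|e^{i\theta}-z_\ell|\ge\sigma_\ell/(2k)$ and $|\xi|\le100\sigma_\ell/k^3$, translation by $\xi$ multiplies the density of $\omega_\ell$ by at most $(1+200/k^2)^2\le1+1/k$. Hence
\[
\int\big(\psi_\ell(\theta)+\psi_\ell(\theta+\xi)\big)\,\omega_\ell(d\theta)\le(2+1/k)A_\ell .
\]
By \eqref{eq:mass}, for every $\xi\in I_{\ell+1}$ there is a $\theta\in I_\ell$ with
\begin{equation}\label{eq:pair}
\psi_\ell(\theta)+\psi_\ell(\theta+\xi)\le\lambda:=2A_\ell+4B/k .
\end{equation}
Next, by \eqref{eq:pigeon}, the nonnegative function $\chi_{\ell+1}-\psi_{\ell+1}$ has $\omega_{\ell+1}$-integral at most $\lambda':=B-A_\ell+B/k$. We apply Markov's inequality twice and use \eqref{eq:mass}. Since $\frac12+\frac13+\frac1k<1$, there is a $\xi_*\in I_{\ell+1}$ with
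\begin{equation}\label{eq:signal}
\chi_{\ell+1}(\xi_*)\le2B,\qquad\chi_{\ell+1}(\xi_*)-\psi_{\ell+1}(\xi_*)\le3\lambda' .
\end{equation}
Because $A_\ell\le B$,
\begin{equation}\label{eq:budget}
\max\{\lambda+2B,\ 2\lambda+3\lambda'\}\le(4+11/k)B\le(4+68/k)L .
\end{equation}
In particular $\eta':=4\eta e^{2\lambda}\le1/2$.

\emph{Step 3: a chain from $0$ to $\xi_*$.}
Let $N=\lceil1/\sigma\rceil$ and $\xi_j=j\xi_*/N$, so that $|\xi_j-\xi_{j-1}|\le\sigma$. For $1\le j\le N$ choose $\theta_j\in I_\ell$ satisfying \eqref{eq:pair} with $\xi=\xi_j$. Set $u_0=v_0=1$ and
\[
u_j=F_\ell(\theta_j+\xi_j)\overline{F_\ell(\theta_j)},\qquad v_j=G_\ell(\theta_j+\xi_j)\overline{G_\ell(\theta_j)} .
\]
At each of the points $\theta_j$ and $\theta_j+\xi_j$, \eqref{eq:small} gives $\big||F_\ell|^2-|G_\ell|^2\big|\le\eta\le\frac12e^{-2\psi_\ell}$, and so $|F_\ell|^2\ge\frac12e^{-2\psi_\ell}$. Thus $|u_j|\ge\frac12e^{-\lambda}$. Let $c_j=v_j/u_j$. The products $u_j\overline{u_{j-1}}$ and $u_j\overline{u_j}$ are balanced, and $c_0=1$, so for $1\le j\le N$,
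\[
|1-c_j\overline{c_{j-1}}|\le\eta',\qquad\big|1-|c_{j-1}|^2\big|\le\eta' .
\]
Subtracting, and using $|c_{j-1}|\ge1/2$, we get $|c_j-c_{j-1}|\le4\eta'$. Therefore $|c_N-1|\le4N\eta'$.

Finally, $F_{\ell+1}(\xi_*)\overline{u_N}$ is balanced, so $|F_{\ell+1}(\xi_*)-\overline{c_N}G_{\ell+1}(\xi_*)|\le2\eta e^\lambda$. Consequently
\[
2e^{-\chi_{\ell+1}(\xi_*)}=|F_{\ell+1}(\xi_*)-G_{\ell+1}(\xi_*)|\le2\eta e^\lambda+16N\eta\, e^{2\lambda-\psi_{\ell+1}(\xi_*)} .
\]
By \eqref{eq:signal}, \eqref{eq:budget}, and $N\le2e^{L/k}$, this implies
\[
1\le\eta e^{\lambda+2B}+8N\eta e^{2\lambda+3\lambda'}\le36e^{-11L/k}<1,
\]
a contradiction.
\end{proof}

\subsection{From witnesses to separators}

\begin{lemma}\label{lem:iterate}
Let $k\ge10^3$ be an integer and $\Lambda=k^{3k+1}$. Suppose that
\[
\tau_0=1/\Lambda,\qquad\tau_j^2\le\tau_{j+1}\le\tau_j/\Lambda\quad(0\le j<J),\qquad\tau_J\le1/n ,
\]
and put $R_0=9(J+1)\Lambda^4(4+81/k)^J$. Then there is an $R_0$-separator each of whose coordinates has the form $e^{-s}$, where $s$ is a nonempty sum of at most $R_0$ numbers $s'$ with positive real part. Each $s'$ satisfies either $|\Im s'|\le\Lambda\Re s'$ or, for some $j<J$,
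\begin{equation}\label{eq:params}
\Re s'\ge\tau_{j+1}/\Lambda,\qquad|\Im s'|\le200\tau_j .
\end{equation}
\end{lemma}

\begin{proof}
Let $L_0=\Lambda^4$ and $L_{j+1}=\lceil(4+80/k)L_j\rceil\le(4+81/k)L_j$. We claim that for every $j\le J$ and every $\sigma\in[\tau_j/\Lambda,\tau_j]$ there is a $(\sigma,L_j)$-witness of size at most $8(j+1)L_j$, whose parameters are of the two kinds in the statement. For $j=0$ this is Lemma \ref{lem:base}. To pass from $j$ to $j+1$, apply Lemma \ref{lem:step} with $\sigma_0=\tau_j$. Its hypotheses hold because $\sigma\le\tau_j/\Lambda=\sigma_k/k$ and
\[
\log(1/\sigma)\le(2^{j+1}+1)\log\Lambda\le4^j\Lambda^4/k\le L_j/k .
\]
The new size is at most $4\big(8(j+1)L_j+2L_{j+1}\big)\le8(j+2)L_{j+1}$, which proves the claim.

Now let $\sigma=\tau_J$ and $L=L_J$, and let $\Phi$ be the resulting witness. Put
\[
V_\x(z)=(1-|z|)\sum_{t\ge0}z^t\,\Phi\x(t).
\]
We have $\sigma d\le1$ and $1-e^{-\sigma}\ge e^{1-L}$. So \eqref{eq:W1} and Cauchy's estimate give a point $z$ with $|z|=e^{-\sigma}$ and
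\begin{equation}\label{eq:V}
\tfrac12|V_\x(z)-V_\y(z)|\ge e^{-8L}.
\end{equation}
By \eqref{eq:W2}, the left side is at most $(9\sigma/|1-z|)^{2L}$. Hence $|1-z|\le9e^4\sigma$, and we can write $z=e^{-s_0}$ with $|\Im s_0|\le\Lambda\Re s_0$.

It remains to expand $V_\x(z)$. We associate to every formula a rooted tree with some marked vertices and one edge for each filter. The identity is a single marked vertex. Applying $K_s$ adds a new root, joined to the old one by an edge with parameter $s$. Taking a product identifies the two roots, and the merged root is marked if either of them was; this is harmless since $x_t^2=x_t$. A \emph{placement} assigns an integer $t_v\ge0$ to each vertex, with no child placed after its parent. The length $|\mathfrak e|$ of an edge $\mathfrak e$ is the distance between its endpoints. Add one more edge, with parameter $s_0$, from the root to the fixed point $-1$. Unwinding the definitions gives
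\[
V_\x(z)=\gamma\sum_{\text{placements}}\ \prod_{v\text{ marked}}x_{t_v}\prod_{\mathfrak e}e^{-s_{\mathfrak e}|\mathfrak e|},\qquad\gamma=z^{-1}\prod_{\mathfrak e}(1-e^{-\Re s_{\mathfrak e}}).
\]
Summing geometric series over the edge lengths shows that the absolute weights $|\gamma|\prod_{\mathfrak e}e^{-|\mathfrak e|\Re s_{\mathfrak e}}$ of the placements add up to at most $1$.

Group the placements into classes according to the order of the vertices, including ties. A class with $r'$ distinct positions is parametrized by all tuples $0\le t_1<\dots<t_{r'}$. On this class the product over edges equals $\prod_j\zeta_j^{t_j-t_{j-1}}$. Here $\zeta_j=e^{-s}$, where $s$ is the sum of the parameters of the edges which cover $[t_{j-1},t_j]$, and this sum always includes $s_0$. Let $E$ index the positions carrying a marked vertex, let $r=\max E$, and let $\zeta=(\zeta_1,\dots,\zeta_r)$. The class contributes
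\[
\gamma\prod_{j\le r'}\zeta_j\prod_{r<j\le r'}(1-\zeta_j)^{-1}\cdot S_\x(\zeta),
\]
while its absolute weight is $|\gamma|\prod_{j\le r'}|\zeta_j|/(1-|\zeta_j|)$. Thus $V_\x(z)$ is a linear combination of the quantities $S_\x(\zeta)/W(\zeta)$, with coefficients which do not depend on $\x$ and whose moduli add up to at most $1$. By \eqref{eq:V}, some class satisfies $|S_\x(\zeta)-S_\y(\zeta)|\ge e^{-8L}W(\zeta)$. The numbers of vertices and of edges are at most $8(J+1)L+1\le R_0$, so this is the required separator.
\end{proof}

We will use Hadamard's three circles theorem in the following form. Let $\beta\in(0,1]$ and $\rho\in(0,1/2]$. If $f$ is holomorphic near the disk $|u-1|\le1+\beta$ and $|f|\le1$ on it, then
\begin{equation}\label{eq:hadamard}
|f(0)|\le\Big(\max_{|u-1|\le\rho}|f(u)|\Big)^\vartheta,\qquad\vartheta=\frac{\log(1+\beta)}{\log((1+\beta)/\rho)}\ge\frac{\beta}{4\log(1/\rho)} .
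\end{equation}

\begin{lemma}\label{lem:move}
Let $\beta,\rho$ be as above and $A\ge2$. Suppose that $u\mapsto\zeta(u)$ is holomorphic near the disk $|u-1|\le1+\beta$, and that $1-|\zeta_j(u)|\ge(1-|\zeta_j(0)|)/A$ on this disk for all $j$. If $\zeta(0)$ is an $R$-separator, then for some $u$ with $|u-1|\le\rho$ the point $\zeta(u)$ is a $CR/\beta$-separator with the same pattern, where $C=C(A,\rho)$.
\end{lemma}

\begin{proof}
On the disk we have $W(\zeta(u))\le A^rW(\zeta(0))$. So the function
\[
f(u)=\frac{S_\x(\zeta(u))-S_\y(\zeta(u))}{2A^rW(\zeta(0))}
\]
is bounded by $1$, and $|S_\x(\zeta(u))-S_\y(\zeta(u))|\ge|f(u)|W(\zeta(u))$. Since $|f(0)|\ge e^{-R}/(2A^R)$, the lemma follows from \eqref{eq:hadamard}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sep}]
(a) Apply Lemma \ref{lem:iterate} with $k=\lceil\sqrt{\log n}/\log\log n\rceil$, with $\tau_j=\Lambda^{-j-1}$, and with the first $J$ such that $\tau_J\le1/n$. Both $\log\Lambda$ and $J$ are of order $\sqrt{\log n}$, so $R_0\le e^{C\sqrt{\log n}}$. By \eqref{eq:params}, the separator has coordinates $e^{-s_j}$ with $|\Im s_j|\le\Lambda^3\Re s_j$. Let $M=4\Lambda^3/\kappa$, and put
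\[
s_j(u)=s_j+Mu\Re s_j,\qquad\zeta_j(u)=e^{-s_j(u)},\qquad\beta=\frac1{2M},\qquad\rho=\frac\kappa4 .
\]
For $|u-1|\le1+\beta$ we have $\Re s_j(u)\ge\frac12\Re s_j$. So Lemma \ref{lem:move} applies with $A=2$, and gives an $e^{C\sqrt{\log n}}$-separator $\zeta(u)$ with $|u-1|\le\rho$. For this $u$,
\[
|\Im s_j(u)|\le\tfrac12\kappa M\Re s_j\le\kappa\Re s_j(u).
\]
The required inequality follows, because $|e^{-s}-e^{-\Re s}|\le|\Im s|e^{-\Re s}$ and $ve^{-v}\le1-e^{-v}$ for $v\ge0$.

(b) Fix $\alpha'$ with $2<\alpha'<\min\{\alpha,3\}$. Let $k$ be a large constant, $Q=(\log n)^3$, and
\[
\tau_0=1/\Lambda,\qquad\tau_{j+1}=\min\{\tau_j/\Lambda,\ Q\tau_j^2\}.
\]
After at most $\lceil\log Q/\log\Lambda\rceil$ steps we have $Q\tau_j\le1/\Lambda$, and from then on $Q\tau_{j+1}=(Q\tau_j)^2$. Hence $\tau_J\le1/n$ for some
\[
J\le\Big(\frac3{\log\Lambda}+\frac1{\log2}\Big)\log\log n+2 .
\]
As $k\to\infty$, the product of the expression in parentheses and $\log(4+81/k)$ tends to $2$. We may therefore fix $k$ so that Lemma \ref{lem:iterate} gives $R_0\le(\log n)^{\alpha'}\le Q$ for large $n$.

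By \eqref{eq:params}, every summand $s'$ satisfies $|\Im s'|\le\Lambda^3\Re s'$ or $|\Im s'|^2\le\Lambda^2\Re s'/Q$. There are at most $Q$ summands. By the Cauchy--Schwarz inequality, each coordinate $\zeta_j=e^{-s_j}$ thus has $|\Im s_j|\le\Lambda^3\Re s_j+\Lambda\sqrt{\Re s_j}$. It follows that
\[
|1-\zeta_j|^2\le\min\{4,|s_j|^2\}\le C\min\{1,\Re s_j\}\le C(1-|\zeta_j|^2).
\]
Let $\xi_j=1/(1-\zeta_j)$. In view of the identity
\begin{equation}\label{eq:horo}
1-|1-1/\xi|^2=(2\Re\xi-1)/|\xi|^2,
\end{equation}
we have shown that $2\Re\xi_j-1\ge c_0$ for a constant $c_0\in(0,1]$. Put
\[
\xi_j(u)=\xi_j+2bu,\qquad\zeta_j(u)=1-1/\xi_j(u),\qquad\beta=\frac{c_0}{8b},\qquad\rho=\frac12 .
\]
For $|u-1|\le1+\beta$ we have $2\Re\xi_j(u)-1\ge\frac12(2\Re\xi_j-1)$ and $|\xi_j(u)|\le13b|\xi_j|$. By \eqref{eq:horo}, Lemma \ref{lem:move} applies with $A=676b^2$. It gives a $C(\log n)^{\alpha'}$-separator $\zeta(u)$ with $\Re u\ge1/2$, and hence $\Re\xi_j(u)\ge b$.
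\end{proof}

\subsection{From total variation to reconstruction}\label{sec:tv}

Write $\dtv(\mu,\mu')=\max_{\mathcal A}|\mu(\mathcal A)-\mu'(\mathcal A)|$. Coupling the deletions shows that
\begin{equation}\label{eq:couple}
\dtv(\mu_{\x,\p},\mu_{\x,\p'})\le\sum_t|p_t-p'_t| .
\end{equation}
The next lemma is the standard minimum distance argument.

\begin{lemma}\label{lem:tv}
Let $\mathcal F\subset[m]^n\times[\delta,1]^n$ and $\Delta\in(0,1]$. Suppose that $\dtv(\mu_{\x,\p},\mu_{\y,\p'})\ge\Delta$ whenever $(\x,\p),(\y,\p')\in\mathcal F$ and $\x\ne\y$. Then the string of an unknown member of $\mathcal F$ can be recovered with probability at least $1-\eps$ from $\lceil Cn\Delta^{-2}\log(mn/(\Delta\eps))\rceil$ traces, where $C$ is universal.
\end{lemma}

\begin{proof}
Divide $[0,1]^n$ into at most $(9n/\Delta)^n$ cubes of side at most $\Delta/(8n)$. For each string and each cube, choose a representative from $\mathcal F$ if there is one. For every two representatives with different strings, fix an event whose probabilities under their trace laws differ by at least $\Delta$. There are at most $(9mn/\Delta)^{2n}$ such events. By Hoeffding's inequality, with probability at least $1-\eps$ all their empirical frequencies are within $\Delta/8$ of the true probabilities.

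Output the string of any representative which predicts all these frequencies to within $\Delta/4$. By \eqref{eq:couple}, the representative of the true string and cube qualifies. Two qualifying representatives agree to within $\Delta/2$ on all the events, so they have the same string.
\end{proof}

It therefore suffices to bound the distance between two trace laws from below. This distance is always at least $\delta^n$, because a trace of length $n$ equals the input. After enlarging the constants in the theorems, we may thus assume that $n$ is large. When the probabilities are attached to positions we may also assume that $m=2$. Indeed, if $x_d\ne y_d$, replace the letter $x_d$ by $1$ and every other letter by $0$. The strings remain distinct, and the distance between their trace laws does not increase.

\section{Proof of the first theorem: Probabilities depending on position}\label{sec:position}

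Let $U=\{z:|z-1|\le1+\delta/4\}$. For $z\in U$ we have $\Re(p_t+q_tz)\ge p_t-\delta/4\ge\frac34p_t$ and $|p_t+q_tz|\le3$. Hence the complex retention probabilities
\[
p_t(z)=\frac{p_t}{p_t+q_tz}
\]
are holomorphic near $U$, and on $U$ they satisfy
\begin{equation}\label{eq:pz}
|p_t(z)|\le4/3,\qquad\Re p_t(z)\ge\delta^2/12 .
\end{equation}
Let $D=n-|\X|$ be the number of deletions, which can be read off from the trace. For a function $g$ of the trace, define
\begin{equation}\label{eq:tilt}
\E^z_{\x,\p}\,g=\frac{\E[z^Dg(\X)]}{\E[z^D]}=\sum_{I\subset[n]}g(\x_I)\prod_{t\in I}p_t(z)\prod_{t\notin I}(1-p_t(z)),
\end{equation}
where $\x_I$ is the subsequence indexed by $I$. The first expression depends only on the law of the trace. The second shows that $\E^0_{\x,\p}\,g=g(\x)$, whatever $\p$ is. Moreover, \eqref{eq:identity} is a polynomial identity in $\p$, so it holds for $\E^z_{\x,\p}$ with $p_t(z)$ in place of $p_t$.

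\begin{lemma}\label{lem:tilt}
Let $\x,\y\in\{0,1\}^n$ and $\p,\p'\in[\delta,1]^n$, and put $\Delta=\dtv(\mu_{\x,\p},\mu_{\y,\p'})$. Let $g_z$ be a function on binary strings of length at most $n$, depending holomorphically on $z$ near $U$. Suppose that $|g_z|\le M$ when $|z-1|\le1/(4n)$, and that $|\E^z_{\x,\p}\,g_z|\le M$ and $|\E^z_{\y,\p'}\,g_z|\le M$ for all $z\in U$. Then, with $c=c(\delta)>0$,
\[
|g_0(\x)-g_0(\y)|\le8M\Delta^{c/\log n}.
\]
\end{lemma}

\begin{proof}
Let $f(z)=(\E^z_{\x,\p}\,g_z-\E^z_{\y,\p'}\,g_z)/(8M)$, so that $|f|\le1$ on $U$. If $|z-1|\le1/(4n)$, then $|z^D-1|\le1/3$. For such $z$ the two numerators in \eqref{eq:tilt} differ by at most $8M\Delta/3$. The two denominators differ by at most $8\Delta/3$ and have modulus at least $2/3$. Since both quotients are bounded by $M$, we get $|f(z)|\le\Delta$. Now apply \eqref{eq:hadamard} with $\beta=\delta/4$ and $\rho=1/(4n)$.
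\end{proof}

The complex weights in \eqref{eq:tilt} can have exponentially large total mass. The conditions on $\zeta$ in Proposition \ref{prop:sep} are chosen so that the expectations we need stay small nevertheless.

\begin{proof}[Proof of Theorem \ref{thm:position}]
Let $\x\ne\y$ be binary strings and let $n$ be large.

(i) Let $\p,\p'\in[\delta,1]^n$ be arbitrary, and let $\Delta=\dtv(\mu_{\x,\p},\mu_{\y,\p'})$. Take the $R$-separator $\zeta$ of Proposition \ref{prop:sep}(a) with $\kappa=\delta/12$, so that $R=e^{C\sqrt{\log n}}$. For $p\in[\delta,1]$, $q=1-p$, $z\in U$, and $\varrho=|\zeta_j|$,
\[
|p+qz|^2-|p\varrho+qz|^2=p(1-\varrho)\big(p(1+\varrho)+2q\Re z\big)\ge\tfrac12\delta p(1-\varrho).
\]
Both moduli on the left are at most $3$, so they differ by at least $\kappa p(1-\varrho)\ge p|\zeta_j-\varrho|$. Therefore $|p\zeta_j+qz|\le|p+qz|$, which means that
\[
|1-p_t(z)+p_t(z)\zeta_j|\le1\qquad(z\in U).
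\]
Let $g({\bf v})=S_{\bf v}(\zeta)$, so that $|g|\le n^r$. By \eqref{eq:identity} and \eqref{eq:pz}, $|\E^z_{\x,\p}\,g|\le(2n)^r$ on $U$, and the same holds for $(\y,\p')$. Since $W(\zeta)\ge1$, Lemma \ref{lem:tilt} with $g_z=g$ gives
\[
e^{-R}\le8(2n)^R\Delta^{c/\log n}.
\]
Hence $\Delta\ge\exp(-CR\log^2n)\ge\exp(-e^{C\sqrt{\log n}})$. We conclude by Lemma \ref{lem:tv} with $\mathcal F=[m]^n\times[\delta,1]^n$.

(ii) Now $\p'=\p$ has period $P$, and constants may depend on $P$. Put $A=16/\delta^2$, and take the $R$-separator $\zeta$ of Proposition \ref{prop:sep}(b) with $b=A^2$ and $R=(\log n)^{\alpha-1}$. Writing $v_j=1-\zeta_j$, we have
\begin{equation}\label{eq:v}
\Re v_j\ge b|v_j|^2,\qquad|v_j|\le1/b,\qquad\Re v_j\ge1-|\zeta_j| .
\end{equation}
This time we let the argument of $S$ move with $z$. Define
\[
\bar p(z)=\frac1P\sum_{t=0}^{P-1}p_t(z),\qquad w_j(z)=1-\frac{v_j}{\bar p(z)},\qquad g_z({\bf v})=S_{\bf v}(w(z)).
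\]
These are holomorphic near $U$ by \eqref{eq:pz}, and $w(0)=\zeta$.

Let $z\in U$ and $a_t=p_t(z)/\bar p(z)$. Then $|a_t|\le A$, and the $a_t$ have average $1$ over each period. By \eqref{eq:v},
\[
|1-p_t(z)+p_t(z)w_j(z)|=|1-a_tv_j|\le\exp\big(-\Re(a_tv_j)+\tfrac12\Re v_j\big).
\]
The product of these factors over any $l$ consecutive positions is therefore at most $C\exp(-\frac12l\Re v_j)$. Summing over the gaps in \eqref{eq:identity}, we get $|\E^z_{\x,\p}\,g_z|\le C^rW(\zeta)$, and likewise for $\y$.

To bound $g_z$ near $z=1$, observe that \eqref{eq:v} implies, for any $p\in[1/b,1]$,
\begin{equation}\label{eq:w}
1-\Big|1-\frac{v_j}p\Big|^2=\frac{2\Re v_j}p-\frac{|v_j|^2}{p^2}\ge\frac{\Re v_j}p\ge1-|\zeta_j| .
\end{equation}
With $p=\bar p(1)$ this gives $w(1)\in\D^r$ and $W(w(1))\le2^rW(\zeta)$. Also $|w_j(1)|\ge1/2$ and $|w_j'|\le C$ on $U$, so $|w_j(z)|\le(1+C/n)|w_j(1)|$ when $|z-1|\le1/(4n)$. All monomials of $S_{\bf v}$ have degree less than $n$, and hence $|g_z|\le C^rW(\zeta)$ for these $z$.

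Lemma \ref{lem:tilt} now gives $e^{-R}\le8C^R\Delta^{c/\log n}$. Thus $\Delta\ge\exp(-C(\log n)^\alpha)$, and we conclude by Lemma \ref{lem:tv} with $\mathcal F=[m]^n\times\{\p\}$.
\end{proof}

\section{Proof of the second theorem: Probabilities depending on letter}\label{sec:letter}

We first treat a constant retention probability. No weighting is needed in this case, which saves a factor $\log n$ in the exponent. Write $\mu_{\x,\delta}$ for the trace law when $p_t=\delta$ for all $t$.

\begin{lemma}\label{lem:constant}
For $\alpha>2$ there is a constant $C=C(\alpha,\delta)$ such that for all distinct $\x,\y\in[m]^n$,
\[
\dtv(\mu_{\x,\delta},\mu_{\y,\delta})\ge\exp(-C(\log n)^\alpha).
\]
\end{lemma}

\begin{proof}
As before, assume that $m=2$ and $n$ is large. Take the $R$-separator $\zeta$ of Proposition \ref{prop:sep}(b) with $b=1/\delta$ and $R=(\log n)^\alpha$, and let $w_j=1-(1-\zeta_j)/\delta$. By \eqref{eq:w} with $p=\delta$, every trace satisfies $|S_{\X}(w)|\le W(w)\le2^rW(\zeta)$. By Lemma \ref{lem:identity}, the expectations of this statistic under the two laws are $\delta^rS_\x(\zeta)$ and $\delta^rS_\y(\zeta)$. Hence
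\[
\delta^re^{-R}W(\zeta)\le2^{r+1}W(\zeta)\,\dtv(\mu_{\x,\delta},\mu_{\y,\delta}),
\]
and the lemma follows since $r\le R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:letter}]
Let $\x\ne\y$. Let $\mu$ be the trace law of $\x$ with letter probabilities $p^{(a)}\ge\delta$, let $\widetilde\mu$ be that of $\y$ with letter probabilities $\widetilde p^{(a)}\ge\delta$, and put $\Delta=\dtv(\mu,\widetilde\mu)$.

Suppose that the letter $a$ occurs $N\ge1$ times in $\x$ and $\widetilde N\ge0$ times in $\y$, and abbreviate $p=p^{(a)}$ and $\widetilde p=\widetilde p^{(a)}$. Under $\mu$ the number of copies of $a$ in the trace is binomial. Its mean is $Np$, and its mean minus its variance is $Np^2$. Since this count lies in $[0,n]$,
\[
|Np-\widetilde N\widetilde p|\le n\Delta,\qquad|Np^2-\widetilde N\widetilde p^{\,2}|\le4n^2\Delta .
\]
From $Np(p-\widetilde p)=(Np^2-\widetilde N\widetilde p^{\,2})-\widetilde p(Np-\widetilde N\widetilde p)$ we obtain $|p-\widetilde p|\le5n^2\Delta/\delta$.

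By \eqref{eq:couple}, if we send both $\x$ and $\y$ through the channel with probabilities $\widetilde p^{(a)}$, then their trace laws are at distance at most $6n^3\Delta/\delta$. Now pass each trace through a second channel, which keeps the letter $a$ with probability $\delta/\widetilde p^{(a)}$. This produces the laws $\mu_{\x,\delta}$ and $\mu_{\y,\delta}$, and does not increase the distance. Lemma \ref{lem:constant} therefore gives
\[
\Delta\ge\frac{\delta}{6n^3}\exp(-C(\log n)^\alpha).
\]
The theorem follows from Lemma \ref{lem:tv}, applied to the family of all pairs $\big(\x,(p^{(x_t)})_{t\in[n]}\big)$ with $p^{(a)}\in[\delta,1]$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BVW} A.~Burudgunte, P.~Valiant, and H.~Wang. Quasipolynomial trace reconstruction. arXiv:2607.04073, 2026.

\bibitem{Chase} Z.~Chase. Separating words and trace reconstruction. In \emph{Proc.\ STOC}, 2021.

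\bibitem{CDLSS} X.~Chen, A.~De, C.~H. Lee, R.~A. Servedio, and S.~Sinha. Polynomial-time trace reconstruction in the smoothed complexity model. arXiv:2008.12386, 2020.

\bibitem{CDRV} M.~Cheraghchi, J.~Downs, J.~Ribeiro, and A.~Veliche. Mean-based trace reconstruction over oblivious synchronization channels. arXiv:2102.09490, 2021.

\bibitem{DOS} A.~De, R.~O'Donnell, and R.~A. Servedio. Optimal mean-based algorithms for trace reconstruction. \emph{Ann.\ Appl.\ Probab.}, 29(2):851--874, 2019.

\bibitem{HHP} L.~Hartung, N.~Holden, and Y.~Peres. Trace reconstruction with varying deletion probabilities. arXiv:1708.02216, 2017.

\bibitem{HMPW} T.~Holenstein, M.~Mitzenmacher, R.~Panigrahy, and U.~Wieder. Trace reconstruction with constant deletion probability and related results. In \emph{Proc.\ SODA}, pages 389--398, 2008.

\bibitem{NP} F.~Nazarov and Y.~Peres. Trace reconstruction with $\exp(O(n^{1/3}))$ samples. In \emph{Proc.\ STOC}, 2017.

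\bibitem{OA1} OpenAI. Uniform quasipolynomial-time trace reconstruction. Preprint, \url{github.com/openai/math}, October 5, 2026.

\bibitem{OA2} OpenAI. A latest-anchor induction with spectrally compact masks for worst-case trace reconstruction. Preprint, \url{github.com/openai/math}, October 5, 2026.

\bibitem{OA3} OpenAI. Quantitative lower bounds for trace reconstruction. Preprint, \url{github.com/openai/math}, September 24, 2026.

\end{thebibliography}

\end{document}
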